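# The Gaussian Multiple Description Rate Region Is Undecidable and Has No Closed Form

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study multiple description coding of the memoryless scalar Gaussian source, with a mean squared error constraint for each subset of the $K$ descriptions. We show that every effectively given convex trade-off occurs exactly, up to scaling and translation, as a slice of the rate region obtained by fixing some of the rates. Consequently, for one fixed $K$ and fixed rational distortions, the rate region has no closed form, no algorithm decides whether a rational rate vector is admissible, and the least rate of one description, with the other rates fixed at suitable rational values, is an uncomputable number. The first two conclusions extend to the minimum sum rate and to the equal-rate problem, as functions of the distortions. In particular, no inner or outer bound expressed through a bounded number of jointly Gaussian auxiliary variables is tight in general. The main tool is a rigidity lemma for optimal Gaussian codes, by which upper bounds on distortions force one set of descriptions to determine another. It embeds arbitrary entropy constraints in the Gaussian problem at finite rates and with no gap.

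## 1 Introduction

A multiple description (MD) code represents a source by $K$ messages. A decoder receives some subset of them and must reach the fidelity prescribed for that subset. The basic question is which rates make this possible, and the central example is the Gaussian source under mean squared error.

For two descriptions, Ozarow [2] proved that the region of El Gamal and Cover [1] is optimal for the Gaussian source, and the answer is an elementary formula. For discrete sources that region is not optimal [3], and neither is its improvement by Zhang and Berger [4]. The Gaussian source has therefore been the natural place to seek a complete solution with many descriptions.

For general $K$, achievable regions have been built from conditional codebooks [5], binning [6], network coding of quantization indices [7] and coset codes [8]. Matching converses are known for special families of decoders. These include individual and central decoders [9, 10], certain symmetric cases [11], and, for the sum rate, tree-structured families [12]. Tian, Mohajer and Diggavi [13] instead sought an approximation. Using lossless multi-level diversity coding as a guide, they placed the region for symmetric distortion constraints between two polytopes a constant distance apart. The asymmetric three-description case was treated in [14]. Both [12] and [13] remark informally that an exact general solution may be impossible.

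In this work we prove, for general distortion constraints, a precise form of that impossibility. The Gaussian MD region is universal: its slices reproduce every trade-off whose defining linear inequalities can be listed by an algorithm. A single region, with $K$ and the distortions fixed, is therefore undecidable. It also cannot be described by any finite formula involving logarithms and optimization over finitely many real parameters.

The main new ingredient is an exact passage from a lossless problem to the Gaussian one. A reduction that loses a constant, as in [13, 14], cannot tell on which side of the boundary a given point lies. We exhibit four descriptions whose distortion constraints are rigid, in the sense that a suitably placed decoder which matches the distortion of the first description must recover that description itself. The proof adds Gaussian noise to the source, as in [2, 13]. It also uses the principle that an optimal quantizer is a good channel code (compare [15]), in a form that we prove. Around these four descriptions we build a system that is admissible exactly when prescribed joint entropies can be approached by random variables. Chan and Grant [16] obtained an embedding of this kind for network coding, where the topology forces functional dependence. In the MD problem every description may depend on the whole source, so dependence has to be forced through distortions.

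The second ingredient realizes convex sets by entropy constraints. Matúš [17] showed that the closure of the entropy region is not polyhedral. Li [18] and Kühne and Yashfe [19] proved undecidability results for entropy vectors, and Yashfe [20] proved that membership in the closure is undecidable when the number of variables is part of the input. Linear rank cones were recently shown not to be semialgebraic [21]. We need a fixed set of variables that realizes an entire prescribed convex set, and we give a direct construction. It uses three familiar devices: the von Staudt encoding of linear maps (see [19]), the copying argument of Zhang and Yeung [23], and the encoding of a computation by local constraints on a grid.

The number of descriptions we need is large, and our distortion constraints are not symmetric. The case $K=3$ and the exact solution under the symmetric constraints of [13] remain open.

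Section 2 defines the problem and reviews the tools. Section 3 treats the rigid four-description system, and Section 4 states the main results. Section 5 embeds entropy constraints in the MD problem. Section 6 realizes convex sets by entropy constraints and proves the main theorems. Section 7 concludes, and Sections 8–10 are appendices with the remaining proofs.

## 2 Notation, problem formulation and review

### 2.1 Notation and problem definition

Let $X$ be a vector of $n$ independent $\mathcal N(0,1)$ samples. A code consists of functions $S_i=S_i(X)$ taking $M_i$ values, for $i\in I_K=\{1,\dots,K\}$. For $A\subseteq I_K$ write $S_A=(S_i,\ i\in A)$ and $u_A=\mathbb E[X|S_A]$. Logarithms are to base 2. For random vectors in $\mathbb R^n$ put
$$\langle u,v\rangle=\tfrac1n\mathbb E[u\cdot v],\qquad \|u\|^2=\langle u,u\rangle ,$$
and write $u\approx v$ if $\|u-v\|\to0$ as $n\to\infty$.

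A distortion vector $\boldsymbol D$ has an entry $D_A\in(0,1]$ for each nonempty $A\subseteq I_K$. The value $D_A=1$ imposes no constraint. A rate vector $\boldsymbol R$ is *$\boldsymbol D$-admissible* if some sequence of codes with $n\to\infty$ satisfies
$$\log M_i\le nR_i+o(n),\qquad \|X-u_A\|^2\le D_A+o(1)$$
for all $i$ and $A$. The admissible vectors form a closed convex set $\mathcal R(\boldsymbol D)$. We also consider
$$R(\boldsymbol D)=\min\{R:(R,\dots,R)\in\mathcal R(\boldsymbol D)\},\qquad R_{\rm sum}(\boldsymbol D)=\min_{\boldsymbol R\in\mathcal R(\boldsymbol D)}\sum_iR_i .$$

Besides the Slepian–Wolf theorem and the conditional entropy power inequality [24], we use the following known facts.

- *Rate-distortion converse.* $H(S_A)\ge\frac n2\log(1/\|X-u_A\|^2)$.
- *Independent codebooks* [5, 10]. Let $X_0,U_1,\dots,U_K$ be jointly Gaussian, with $X_0\sim\mathcal N(0,1)$ and the $U_i$ independent. If $\sum_{i\in A}R_i\ge I(X_0;U_A)$ for all $A$, then $\boldsymbol R$ is admissible for $D_A=\mathrm{Var}(X_0|U_A)$.
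- *Talagrand's inequality* [25]. Any law $P$ on $\mathbb R^n$ can be coupled with $Q=\mathcal N(0,\tau I)$ so that the mean squared Euclidean distance is at most $(2\tau\ln2)D(P\|Q)$.
- *Covering* [26]. For fixed $a/b\ge1$, a ball of radius $a$ in $\mathbb R^n$ is covered by $2^{o(n)}(a/b)^n$ balls of radius $b$.

### 2.2 A brief review of entropy vectors

For a finite set $E$, let $\overline\Gamma_E^*$ be the closure of the set of functions $A\mapsto H(Z_A)$, where $(Z_e)_{e\in E}$ are finite-valued random variables. This set is a convex cone [22]. It therefore contains the nonnegative multiples of conditional entropy vectors $A\mapsto H(Z_A|V)$.

A *specification* $(E,\mathcal A,\eta)$ consists of a family $\mathcal A$ of nonempty subsets of $E$ that includes the singletons, and numbers $0\le\eta(A)\le\sum_{e\in A}\eta(e)$ for $A\in\mathcal A$. Its solution set is
$$\mathcal G=\{g\in\overline\Gamma_E^*:\ g(A)=\eta(A)\text{ for all }A\in\mathcal A\}.$$

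### 2.3 Closed forms and effective convex sets

A subset of $\mathbb R^k$ *has a closed form* if it is defined by a finite formula built from real constants, real variables, arithmetic, $\exp$, $\log$, inequalities, logical connectives, and quantifiers over real variables. A function has a closed form if its graph does.

This class is closed under optimization over finitely many parameters, topological closure and convex hulls. It contains every bound expressed through mutual informations and conditional variances of a bounded number of jointly Gaussian variables. By Wilkie's theorem [27], a subset of $\mathbb R$ with a closed form is a finite union of points and intervals.

An *effective convex set* is a set
$$\mathcal C=\{\boldsymbol z\in[0,1]^d:\ \ell_k(\boldsymbol z)\ge0,\ k=1,2,\dots\},$$
where $\ell_1,\ell_2,\dots$ is a computable sequence of affine forms with integer coefficients. A real number is *computable* if an algorithm approximates it to any requested accuracy.

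## 3 A rigid system with four descriptions

### 3.1 The operating point

Write a source sample as $U_1+U_2+U_3+U_4+N$, a sum of independent Gaussians with variances $\frac{21}{64},\frac{21}{64},\frac{21}{64},\frac3{256},\frac1{256}$. The conditional variance given any $k$ of the $U_i$ is at least $4^{-k}$. Independent codebooks therefore achieve
$$R_1=\dots=R_4=1,\quad D_1=D_2=D_3=\tfrac{43}{64},\quad D_4=\tfrac{253}{256},\quad D_{123}=\tfrac1{64},\quad D_{1234}=\tfrac1{256}.\tag{1}$$

We shall add further descriptions to these four. In the code just described, the modular sum of the second and third indices is useless on its own for estimating the source. Additional descriptions can carry arbitrary functions of this sum, and this is where the entropy constraints will be placed.

### 3.2 Rigidity

The following estimates are proved in Appendix 8. Here $N_\tau$ denotes an $\mathcal N(0,\tau I)$ vector independent of everything else.

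**Lemma 3.1** *Let $S,S'$ be finite-valued functions of $X$, with $u=\mathbb E[X|S]$ and $u'=\mathbb E[X|S']$.*

1. *If $I(S;S')=o(n)$, then $\langle u,u'\rangle\to0$.*
2. *If $Y\approx Y'$ and $\tau>0$ is fixed, then $H(S|Y')\le H(S|Y+N_\tau)+o(n)$.*
3. *Suppose $H(S)\le nR+o(n)$ and $\|X-u\|^2\le2^{-2R}+o(1)$. Then both relations hold with equality. Moreover, on an enlarged probability space, $X\approx u+G$ with $G\sim\mathcal N(0,2^{-2R}I)$ independent of $S$.*
4. *Under the hypothesis of part 3, if $G'\sim\mathcal N(0,2^{-2R}I)$ is independent of $S$ and $Y'\approx u+G'$, then $H(S|Y')=o(n)$.*

Consider any MD problem that contains the rates and constraints (1). Call a set $B$ of descriptions a *basis* if $4\notin B$, its total rate is 3, $D_B=\frac1{64}$ and $D_{B\cup\{4\}}=\frac1{256}$. Thus $\{1,2,3\}$ is a basis.

**Lemma 3.2** *Let $T$ be a set of descriptions with $2,3\notin T$ and $D_T=\frac{43}{64}$. Suppose each of $T\cup\{2\}$ and $T\cup\{3\}$ is contained in a basis. Then every sequence of codes meeting the rates and constraints satisfies*
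$$H(S_1)=n+o(n),\qquad H(S_1|S_T)=o(n).$$

**Proof.** *Step 1: the estimates add.* Let $B$ be a basis. Lemma 3.1(3) gives $H(S_{B\cup\{4\}})=4n+o(n)$, which is the total rate of this set. Hence each subset of $B\cup\{4\}$ has full entropy, and disjoint subsets have mutual information $o(n)$. In particular $H(S_1)=n+o(n)$.

By Lemma 3.1(1) and (3),
$$\|X-u_B-u_4\|^2=1-\|u_B\|^2-\|u_4\|^2+o(1)\le\tfrac1{256}+o(1)=\|X-u_{B\cup\{4\}}\|^2+o(1).$$
Since conditional expectation is an orthogonal projection, this gives the first relation below. The same argument applied to $u_1,u_2,u_3$ gives the other two:
$$u_{B\cup\{4\}}\approx u_B+u_4,\qquad u_{123}\approx u_1+u_2+u_3,\qquad\|u_1\|^2\to\tfrac{21}{64}.\tag{2}$$

*Step 2: a basis can be decoded from a noisy source.* Let $Y=X+N_{3/256}$. Applying Lemma 3.1(3) to $B\cup\{4\}$ and using (2), we obtain
$$Y-u_4\approx u_B+(G+N_{3/256}).$$
The vector in parentheses is $\mathcal N(0,\frac1{64}I)$ and independent of $S_B$. Lemma 3.1(4) yields
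$$H(S_B|Y,S_4)=o(n).\tag{3}$$

*Step 3: all bases give the same estimate.* Put $S=S_{1234}$ and $n\delta=H(S_B|S)$. Then $h(X|S,S_B)=h(X)-4n-n\delta+o(n)$. We use (3), the maximum entropy bound for $h(Y|S)$, and the conditional entropy power inequality for $h(Y|S,S_B)$:
$$n\delta=h(Y|S)-h(Y|S,S_B)+o(n)\le\frac n2\log\frac4{2^{-2\delta}+3}+o(n).$$
Thus $1+3\cdot2^{2\delta}\le4+o(1)$, and $\delta\to0$.

Now $H(S,S_B)=4n+o(n)$, so $\mathbb E[X|S,S_B]$ still has distortion $\frac1{256}+o(1)$. By orthogonal projection, $u_{B\cup\{4\}}\approx\mathbb E[X|S,S_B]\approx u_{1234}$. Together with (2), this shows
$$u_B\approx u_1+u_2+u_3.\tag{4}$$

*Step 4: $T$ recovers the first description.* By Step 1 and Lemma 3.1(1), both $\langle u_T,u_2\rangle$ and $\langle u_T,u_3\rangle$ tend to zero. For a basis $B\supseteq T$, (4) gives
$$\|u_T\|^2=\langle u_T,u_B\rangle=\langle u_T,u_1\rangle+o(1).$$
Therefore $\|u_T-u_1\|^2=\|u_1\|^2-\|u_T\|^2+o(1)\le o(1)$, by (2) and $D_T=\frac{43}{64}$. With $N=N_{1/64}$ we conclude
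$$\begin{aligned}
H(S_1|S_T)&\overset{(a)}\le H(S_1|u_1+N)+o(n)\\
&\overset{(b)}\le H(S_1|u_1+N,S_2,S_3)+o(n)\\
&\le H(S_{123}|u_1+u_2+u_3+N)+o(n)\overset{(c)}=o(n).
\end{aligned}$$
Here (a) is Lemma 3.1(2). Step (b) holds because $I(S_1;S_{23}|u_1+N)\le I(S_1;S_{23})=o(n)$. Step (c) follows from (2) and Lemma 3.1(4). ∎

## 4 Main results

### 4.1 The rate region

Let $\mathcal D=\{1,\frac{253}{256},\frac{43}{64},\frac1{64},\frac1{256}\}$.

**Theorem 4.1** *Let $\mathcal C\subseteq[0,1]^d$ be a nonempty effective convex set. There exist $K$, a distortion vector $\boldsymbol D$ with entries in $\mathcal D$, a rational vector $\boldsymbol R^\circ\in[0,1]^{K-d}$, a rational $\lambda>0$ and a rational vector $\boldsymbol\gamma$, such that*
$$\{\boldsymbol\rho\in\mathbb R_+^d:\ (\boldsymbol R^\circ,\boldsymbol\rho)\in\mathcal R(\boldsymbol D)\}=\boldsymbol\gamma+\lambda\,\mathcal C+\mathbb R_+^d .$$

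*Remark:* Every such slice is closed, convex and closed under increasing the rates. The theorem shows that, among effectively given trade-offs over a bounded range, there is no further restriction on its shape.

**Theorem 4.2** *There is a constant $K_0$ such that, for every $K\ge K_0$, some fixed $\boldsymbol D$ with entries in $\mathcal D$ has the following properties.*

1. *The region $\mathcal R(\boldsymbol D)$ has no closed form.*
2. *No algorithm decides whether a given rational vector belongs to $\mathcal R(\boldsymbol D)$.*
3. *For certain rational values of $K-1$ of the rates, the least admissible value of the remaining rate is an uncomputable number.*

*Remark:* Part 1 applies to all Gaussian bounds at once. For $K\ge K_0$, no inner bound evaluated over a bounded number of jointly Gaussian variables equals this region, even after time sharing. Neither does an Ozarow-type outer bound optimized over finitely many noise variances.

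### 4.2 The sum rate and the equal-rate problem

**Theorem 4.3** *The constant $K_0$ can be chosen so that, for every $K\ge K_0$, neither $R_{\rm sum}(\boldsymbol D)$ nor $R(\boldsymbol D)$ has a closed form as a function of $\boldsymbol D$. For each of these functions there is a rational $\theta$ such that no algorithm decides, given a rational $\boldsymbol D$, whether the value is at most $\theta$.*

*Remark:* These theorems concern the exact region. They do not exclude an algorithm that approximates it when a tolerance is allowed in every rate. They also do not exclude a single-letter expression whose auxiliary variables have unrestricted distributions, although no algorithm could decide membership from such an expression.

## 5 Embedding entropy constraints in the Gaussian problem

### 5.1 The construction

Fix a specification $(E,\mathcal A,\eta)$ with $\sum_{e\in E}\eta(e)\le1$. Fix also subsets $E_1,\dots,E_d$ of $E$, rates $\rho_r\ge0$ and distortions $\Delta_r\in(0,\frac1{256}]$. The MD problem is given in Tables 1 and 2, where $A$ ranges over $\mathcal A$ and $r$ over $I_d$. Decoders that are not listed have distortion 1.

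*Table 1: Descriptions.*

| Description | Rate |
|---|---|
| $1,2,3,4$ | $1$ |
| $e\in E$ | $\eta(e)$ |
| $p_A$ | $1+\eta(A)-\sum_{e\in A}\eta(e)$ |
| $q_A$ | $1-\eta(A)$ |
| $t_r$ | $\rho_r$ |

*Table 2: Decoders.*

| Decoder | Distortion |
|---|---|
| $\{1\},\ \{2\},\ \{3\},\ A\cup\{p_A\}$ | $43/64$ |
| $\{4\}$ | $253/256$ |
| $\{1,2,3\},\ A\cup\{p_A,q_A,2\},\ A\cup\{p_A,q_A,3\}$ | $1/64$ |
| each set of the previous row, together with $4$ | $1/256$ |
| $A\cup\{q_A,1,2\}$ | $1/64$ |
| $E_r\cup\{t_r,1,2,4\}$ | $\Delta_r$ |

The sets in the third row of Table 2 have total rate 3, so they are bases.

**Theorem 5.1** *The rates in Table 1 are admissible for the distortions in Table 2 if and only if some $g\in\mathcal G$ satisfies*
$$\rho_r+\tfrac12\log(256\Delta_r)\ge1-g(E_r),\qquad r\in I_d.\tag{5}$$

*Remark:* Take $d=0$ and let $\mathcal A$ contain all nonempty subsets of $E$. Then $\overline\Gamma_E^*$, truncated by $\sum_eg(e)\le1$, is an affine section of a Gaussian MD region. For four random variables this uses 38 descriptions.

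### 5.2 The converse

Given a sequence of codes, pass to a subsequence on which $g(A)=\lim\frac1nH(S_A|S_1)$ exists for all $A\subseteq E$. Then $g\in\overline\Gamma_E^*$.

For $A\in\mathcal A$, the set $T=A\cup\{p_A\}$ has total rate $1+\eta(A)$ and satisfies the hypotheses of Lemma 3.2. Hence
$$H(S_A|S_1)\le H(S_T)+H(S_1|S_T)-H(S_1)\le n\eta(A)+o(n).$$
The rate-distortion converse for the last two rows of Table 2 gives
$$3\le2+(1-\eta(A))+g(A),\qquad\tfrac12\log\tfrac1{\Delta_r}\le3+\rho_r+g(E_r).$$
So $g(A)=\eta(A)$ on $\mathcal A$, and (5) holds. ∎

### 5.3 Achievability

Let $g\in\mathcal G$ satisfy (5), and fix $\epsilon>0$. The constants in $O(\epsilon)$ below depend only on the problem.

*Quantization.* Take a code of fixed length that meets (1) within $\epsilon$, and apply it to many consecutive blocks of total length $n$. Call its outputs $V_1,\dots,V_4$. With probability tending to one, the error of the decoder that has all four lies in a ball of squared radius $n(2^{-8}+2\epsilon)$.

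Put $b_r=\rho_r+g(E_r)-1$. By (5), $b_r\ge0$ and $2^{-8-2b_r}\le\Delta_r$. Covering the ball by successively smaller balls gives a further bit string $V_5$. For each $b\in\{b_1,\dots,b_d,1\}$, a prefix of $V_5$ of length $n(b+O(\epsilon))$ reduces the distortion to $2^{-8-2b}+O(\epsilon)$. All reconstructions have Euclidean length $O(\sqrt n)$, so error events of vanishing probability do not affect the limiting distortions.

*Descriptions.* Choose a distribution with rational probabilities whose entropy vector is within $\epsilon$ of $g$. For suitable large $n$, let $\mathcal T$ be its type class of length $n$, and let $\mathcal T_A$ be the projection of $\mathcal T$ on the variables in $A$. Then $|\mathcal T_A|=2^{n(g(A)+O(\epsilon))}$. By permutation symmetry, all fibers of $\mathcal T\to\mathcal T_A$ have the same size.

Since $g(E)\le1$, there is a multiple $M$ of $|\mathcal T|$ between $2^{n(1+\epsilon)}$ and twice that number. Regard $V_1,V_2,V_3$ as elements of $\mathbb Z_M$. Fix a map $\zeta:\mathbb Z_M\to\mathcal T$ with equal fibers, and set
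$$W=V_2+V_3,\qquad(Z_e)_{e\in E}=\zeta(W).$$
Identify each $\mathcal T_e$ with a cyclic group. Draw independent uniformly random functions $\varphi_e:\mathbb Z_M\to\mathcal T_e$ and $\psi_A:\mathbb Z_M\to\{1,\dots,M_{p_A}\}$, where
$$M_{p_A}=\Big\lceil2^{n\epsilon}M|\mathcal T_A|\Big/\prod_{e\in A}|\mathcal T_e|\Big\rceil .$$
The descriptions are as follows.

- $S_i=V_i$ for $i\le4$.
- $S_e=Z_e+\varphi_e(V_1)$ and $S_{p_A}=\psi_A(V_1)$.
- $S_{q_A}$ is the position of $W$ among the $M/|\mathcal T_A|$ values that give the same $Z_A$.
- $S_{t_r}$ is the position of $W$ among the values that give the same $Z_{E_r}$, followed by the prefix of $V_5$ for $b_r$.

Their rates are those of Table 1 within $O(\epsilon)$.

*Decoding.* The decoder $A\cup\{p_A\}$ looks for $v\in\mathbb Z_M$ such that $(S_e-\varphi_e(v))_{e\in A}\in\mathcal T_A$ and $\psi_A(v)=S_{p_A}$. A given $v\ne V_1$ passes this test with probability at most $2^{-n\epsilon}/M$. So for some fixed choice of the functions, all these decoders recover $V_1$ with probability tending to one.

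Any decoder that knows $V_1$, $S_A$ and $S_{q_A}$ obtains $Z_A$ and then $W$. With either $V_2$ or $V_3$ it obtains both. The same applies to $E_r$ and $t_r$, and that decoder also has $V_4$ and its prefix of $V_5$. Every constraint in Table 2 is thus met within $O(\epsilon)$. Letting $\epsilon\to0$ completes the proof of Theorem 5.1. ∎

### 5.4 Extension to the sum rate and to equal rates

**Lemma 5.1** *Suppose $\eta$ is rational and every $\rho_r=1$. There are integers $K',\nu$ and a $K'$-description distortion vector $\boldsymbol D'$, whose entries are $\Delta_1,\dots,\Delta_d$ and fixed rationals, such that the following are equivalent:*

1. *Table 1 is admissible for Table 2;*
2. *$R(\boldsymbol D')\le1/\nu$;*
3. *$R_{\rm sum}(\boldsymbol D')\le K'/\nu$.*

**Proof.** Let $\nu$ be a common denominator of the rates. Split each description into pieces of rate $1/\nu$, giving $k$ pieces in all. Impose each old constraint on the set of all pieces of its descriptions, taking the smallest if several fall on the same set. Add $5\nu k$ new descriptions, so that $K'=k+5\nu k$. Require distortion $2^{-10}$ from any $5\nu$ new descriptions, and from any piece together with any $5\nu-1$ new descriptions.

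Clearly 2 implies 3. Assume 3, and take a minimizing rate vector. Let $R_j$ be the rate of piece $j$, and $\bar R$ the average rate of the new descriptions. Averaging the rate-distortion converse gives $\bar R\ge1/\nu$ and $R_j+(5\nu-1)\bar R\ge5$. The sum rate equals
$$\sum_{j=1}^k\big(R_j+(5\nu-1)\bar R\big)+k\bar R\ \ge\ 5k+\frac k\nu=\frac{K'}\nu .$$
Equality forces $R_j=1/\nu$ for all $j$. Merging the pieces gives 1.

Assume 1, and use the code of Section 5.3. Split its descriptions evenly, and append those of nominal rate zero to every piece, at a cost of $O(\epsilon)$. Here $b_r=g(E_r)\le1$. So every piece is a function of $V=(V_1,\dots,V_5)$, which has rate $5+O(\epsilon)$ and distortion $2^{-10}+O(\epsilon)$.

Every piece has entropy at least $n(1/\nu-O(\epsilon))$. For pieces of $t_r$, this follows from the rate-distortion converse for the last row of Table 2: that decoder attains $2^{-8-2g(E_r)}+O(\epsilon)$, while $H(S_{E_r}|S_1)\le\log|\mathcal T_{E_r}|$. For the other pieces it follows from the same converse for a set $B\cup\{4\}$ containing them, with $B$ a basis.

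Thus the conditional entropy of $V$ given any piece is at most $n(5-1/\nu+O(\epsilon))$. Repeat the code many times, and let the new descriptions be independent random bin indices of the sequence of values of $V$, at rate $1/\nu+O(\epsilon)$. By the Slepian–Wolf theorem every new decoder recovers that sequence. This gives 2. ∎

## 6 Realizing convex sets by entropy constraints

### 6.1 Linear equations in nonnegative power series

We work with formal series $F=\sum_{i,j\ge0}\mu(i,j)x^iy^j$ whose coefficients are nonnegative reals. The *moments* of $F$ are
$$F(1,1)=\sum\mu(i,j),\qquad\partial_xF(1,1)=\sum i\,\mu(i,j),\qquad\partial_yF(1,1)=\sum j\,\mu(i,j).$$
An *elementary system* in unknown series $F_0,\dots,F_s$ consists of $F_0=1$ and finitely many equations of the forms
$$F_\alpha=\sum_{\beta\in J}F_\beta\ \ (\alpha\notin J),\qquad F_\alpha=xF_\beta,\qquad F_\alpha=yF_\beta\ \ (\alpha\ne\beta).\tag{6}$$

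**Lemma 6.1** *For every nonempty effective convex set $\mathcal C\subseteq[0,1]^d$ there are an elementary system and rational triples $m^0,\dots,m^s$ such that:*

1. *every solution has $(F_1(0,0),\dots,F_d(0,0))\in\mathcal C$;*
2. *for every $\boldsymbol z\in\mathcal C$ there is a solution in which each $F_\sigma$ has moments $m^\sigma$, and $F_r(0,y)=z_r$ for $r\in I_d$.*

The proof, in Appendix 9, writes a computation into the coefficients. The moments do not depend on $\boldsymbol z$, which is what will allow all rates but $d$ to be held fixed.

### 6.2 From series to entropies

**Lemma 6.2** *Suppose an elementary system has a solution with rational moments $m^0,\dots,m^s$, and let $d\le s$. There are a specification with rational $\eta$, sets $E_r\subseteq E$ and rationals $c_r$, for $r\in I_d$, such that:*

1. *for every $g\in\mathcal G$ there is a solution with $F_r(0,0)\le c_r-g(E_r)$ for all $r$;*
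2. *for every solution with the given moments there is $g\in\mathcal G$ with $F_r(0,1)=c_r-g(E_r)$ for all $r$.*

The proof is in Appendix 10. It extends finitely many random variables to a Markov chain with two infinite arms. The coefficient $\mu(i,j)$ is then a conditional mutual information between position $i$ of one arm and position $j$ of the other.

### 6.3 Proofs of the main theorems

**Proof of Theorem 4.1.** Apply Lemmas 6.1 and 6.2. A vector $\boldsymbol z\in\mathbb R^d$ lies in $\mathcal C+\mathbb R_+^d$ if and only if some $g\in\mathcal G$ has $c_r-g(E_r)\le z_r$ for all $r$.

Choose a rational $\lambda>0$ with $\lambda\sum_e\eta(e)\le1$. The specification $\lambda\eta$ has solution set $\lambda\mathcal G$. Put $\gamma_r=1-\lambda c_r$. By Theorem 5.1, the resulting MD problem is admissible if and only if
$$\Big(\rho_r+\tfrac12\log(256\Delta_r)\Big)_{r\in I_d}\in\boldsymbol\gamma+\lambda\,\mathcal C+\mathbb R_+^d.\tag{7}$$
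Each point of $\boldsymbol\gamma+\lambda\mathcal C$ has coordinates of the form $1-\lambda g(E_r)$, so this set lies in $[0,1]^d$. Setting every $\Delta_r=\frac1{256}$ proves the theorem. ∎

**Proof of Theorems 4.2 and 4.3.** Let $\omega=\sum4^{-k}$, summed over those $k\ge1$ for which the $k$-th Turing machine halts. This number is uncomputable, since its approximations would decide the halting problem. It is also the limit of a computable nondecreasing sequence of rationals. Hence
$$\mathcal C=\{\boldsymbol z\in[0,1]^3:\ z_1\ge\omega,\ \ k(k+1)z_3\ge(2k+1)(1-z_2)-1\text{ for all }k\ge1\}$$
is an effective convex set. The extreme points of $\mathcal C+\mathbb R_+^3$ are $(\omega,1-\frac1k,\frac1{k^2})$ for $k\ge1$, and $(\omega,1,0)$.

Take the MD problem of Theorem 4.1 for this set. If $\mathcal R(\boldsymbol D)$ had a closed form, so would the slice, its set of extreme points, and the set of second coordinates of those points. The last set is countably infinite, contradicting Wilkie's theorem.

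With $\rho_2=\rho_3=1$, the least admissible $\rho_1$ is $\gamma_1+\lambda\omega$, which is uncomputable. An algorithm for membership would compute it by bisection. This proves the three claims of Theorem 4.2.

For Theorem 4.3, fix all $\rho_r=1$ and apply Lemma 5.1, with $\theta=1/\nu$ for $R$ and $\theta=K'/\nu$ for $R_{\rm sum}$. Consider the triples $(\Delta_1,\Delta_2,\Delta_3)\in(0,\frac1{256}]^3$ at which the function is at most $\theta$. By (7), the coordinatewise map $\Delta\mapsto1+\frac12\log(256\Delta)$ takes this set onto
$$(\boldsymbol\gamma+\lambda\mathcal C+\mathbb R_+^3)\cap(-\infty,1]^3 .$$
The second coordinates of its extreme points again form a countably infinite set, so the function has no closed form. With $\Delta_2=\Delta_3=\frac1{256}$, the threshold for $\Delta_1$ is the uncomputable number $2^{2(\gamma_1+\lambda\omega)-10}$, which gives undecidability.

Finally, adding descriptions that occur in no constraint extends both theorems to all larger $K$. ∎

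## 7 Conclusion

The Gaussian MD problem contains the problem of characterizing entropy vectors exactly, using four nontrivial distortion values and fixed rates of at most one bit. As a result it has no closed-form solution for large $K$, and its admissibility question is undecidable. This gives a reason for the two directions the subject has taken: exact results for structured families of decoders [9–12], and approximations [13, 14].

We have not tried to minimize $K_0$. It would be interesting to find the least $K$ for which no closed form exists, and to know whether symmetric distortion constraints restore one.

## 8 Proof of Lemma 3.1

*Part 1.* Let $(\tilde X,\tilde u')$ be an independent copy of $(X,u')$. For $|\theta|<1$, Jensen's inequality gives
$$\mathbb Ee^{\theta u\cdot\tilde u'}\le\mathbb Ee^{\theta X\cdot\tilde X}=(1-\theta^2)^{-n/2}.$$
The variational formula for relative entropy then gives
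$$\theta\langle u,u'\rangle\le\tfrac{\ln2}nI(S;S')-\tfrac12\ln(1-\theta^2).$$
Let $n\to\infty$, divide by $|\theta|$, and let $\theta\to0$ from either side.

*Part 2.* The vector $Y+N_\tau$ is a function of $Y'$ and $Y-Y'+N_\tau$. Hence
$$\begin{aligned}I(S;Y+N_\tau)&\le I(S;Y')+h(Y-Y'+N_\tau)-h(N_\tau)\\&\le I(S;Y')+\tfrac n2\log\big(1+\|Y-Y'\|^2/\tau\big).\end{aligned}$$

*Part 3.* Put $\Delta=2^{-2R}$. Since $h(X|S)=h(X)-H(S)$,
$$D\big(P_{X-u|S}\,\big\|\,\mathcal N(0,\Delta I)\,\big|\,P_S\big)=\big[H(S)-nR\big]+\frac{n\log e}2\Big[\frac{\|X-u\|^2}\Delta-1\Big].$$
The left side is nonnegative, and each term on the right is at most $o(n)$. So all three are $o(n)$. Applying Talagrand's inequality for each value of $S$ gives $G$.

*Part 4.* The pairs $(S,G')$ and $(S,G)$ have the same law. We may therefore adjoin $X'$ to $(S,G',Y')$ so that $(S,G',X')$ has the law of $(S,G,X)$. Then $X'\approx Y'$. By part 2 and the maximum entropy bound, for every $\tau>0$,
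$$H(S|Y')\le H(S)-I(S;X+N_\tau)+o(n)\le nR-\frac n2\log\frac{1+\tau}{\Delta+\tau}+o(n).$$
The coefficient of $n$ tends to zero as $\tau\to0$. ∎

## 9 Proof of Lemma 6.1

Inequalities between series are meant coefficientwise.

*Step 1: a computation on the grid.* Put $z_0=1$. For each $\ell_k$ in turn, add its positive terms one $z_r$ at a time, subtract its negative terms in the same way, and then undo these operations in reverse order. This is a computable sequence of increments $\pm z_r$. For $\boldsymbol z\in[0,1]^d$, all its partial sums are nonnegative exactly when $\boldsymbol z\in\mathcal C$.

Take a Turing machine that starts on a blank tape and emits this sequence. Its state at each step determines one increment, which is $0$ while it is computing. Let $a(i,j)$ be the content of tape cell $j-i$ at time $i$, including the state if the head is there. The head starts at cell 0, and we set $a(i,j)$ to be blank if $i<0$ or $j<0$. There is a function $f$ on a finite alphabet such that
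$$a(i,j)=f\big(a(i-1,j-2),\,a(i-1,j-1),\,a(i-1,j)\big)$$
for all $i,j\ge0$ other than $(0,0)$. For a symbol $a$ that contains the head, let $s_a(\boldsymbol z)\in[-1,1]$ be its increment.

Introduce nonnegative arrays $w$ and $b_a$, for nonblank $a$, that vanish outside the quadrant $i,j\ge0$. Write $b_{\rm blank}=1-\sum_ab_a$, and let $\delta$ be the indicator of $(0,0)$. For all $i,j\ge0$ and all symbols $a,a',a''$ impose
$$\begin{gathered}
b_{a(0,0)}(i,j)\ge\delta(i,j),\\
b_{f(a,a',a'')}(i,j)\ge b_a(i-1,j-2)+b_{a'}(i-1,j-1)+b_{a''}(i-1,j)-2-\delta(i,j),\\
0\le w(i,j)-w(i,j-1)\le i\cdot\mathbf 1\{j=0\},\\
w(i,j)\le w(i-1,j)+s_a(\boldsymbol z)+2\big(1-b_a(i-1,j)\big)\quad\text{if $a$ contains the head.}
\end{gathered}\tag{8}$$

By induction on $i$, the first two lines force $b_{a(i,j)}(i,j)\ge1$. The third says that $w(i,j)=w_i$ with $0\le w_i\le i$. The fourth then bounds $w_i$ by the sum of the first $i$ increments. So (8) implies $\boldsymbol z\in\mathcal C$. Conversely, for $\boldsymbol z\in\mathcal C$, the indicators of the computation and the partial sums satisfy (8).

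Now pass to generating series. Add nonnegative unknowns $\Omega_0,Z_r,U_r$ with
$$(1-x)^2(1-y)\Omega_0=1,\qquad Z_r\le1,\qquad(1-x)(1-y)U_r=Z_r.$$
Then $Z_r$ is a constant $z_r\in[0,1]$. The arrays $1$, $z_r$ and $i\cdot\mathbf 1\{j=0\}$ on the quadrant have series $(1-x)\Omega_0$, $U_r$ and $x(1-y)\Omega_0$. Altogether we obtain finitely many inequalities
$$\sum_\sigma p_\sigma F_\sigma+q\ge0,\qquad p_\sigma,q\in\mathbb Z[x,y],\tag{9}$$
in nonnegative unknown series. Every solution has $\boldsymbol z\in\mathcal C$. Every $\boldsymbol z\in\mathcal C$ has a solution with all $F_\sigma\le\Omega_0$, because the coefficients of $\Omega_0$ are $i+1$.

*Step 2: making the moments constant.* Write $\hat F=F(x^3/2,y/2)$. Introduce an unknown $\Omega$ with $(1-x^3/2)^2(1-y/2)\Omega=1$, so that $\Omega=\hat\Omega_0$. Replace each inequality (9) by
$$\sum_\sigma\hat p_\sigma G_\sigma+\hat q+M(x+x^2)\Omega\ge0,\tag{10}$$
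in nonnegative unknowns $G_\sigma$. Here $M$ is twice the sum of the absolute values of all coefficients of the $p_\sigma$.

Given a solution of (10), keep the terms whose exponent of $x$ is divisible by 3 and undo the substitution. This gives a solution of (9) with the same constant terms.

Conversely, given a solution of (9) with $F_\sigma\le\Omega_0$, set
$$G_\sigma=(1-x)^2\hat F_\sigma+2x\Omega=\hat F_\sigma+2x(\Omega-\hat F_\sigma)+x^2\hat F_\sigma\ \ge0 .$$
At exponents of $x$ divisible by 3, (10) reduces to (9). At the other exponents it holds by the choice of $M$, since $x^iy^j\Omega_0\le\Omega_0$ for all $i,j$.

All these series converge near $(1,1)$. Because of the factor $(1-x)^2$, the moments of $G_\sigma$ equal those of $2x\Omega$, which are rational and independent of $\boldsymbol z$. The series $G_\sigma$ that comes from $Z_r$ satisfies $G_\sigma(0,y)=z_r$.

*Step 3: elementary form.* Clear denominators, and turn each inequality into an equation by a nonnegative slack series. Move the negative terms to the other side, and add $F_0=1$ to both sides. Each side is now a nonempty sum of terms $x^iy^jF$, with repetitions, where $F$ is an unknown.

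Give each occurrence its own unknown, built from a copy of $F$ by successive multiplications by $x$ and $y$. Equate both sums to one further unknown. All equations now have the forms (6). Every new unknown is a fixed $\mathbb Z[x,y]$-linear combination of $1$, $\Omega$ and the $G_\sigma$. So in the solutions of Step 2 its moments are also fixed rationals. Finally, number the unknowns so that $F_r$ is the series $G_\sigma$ that comes from $Z_r$. ∎

## 10 Proof of Lemma 6.2

*The variables.* Consider the directed graph on $\{0,\pm1,\pm2\}$ with *$x$-edges* $0\to1$, $1\to2$, $2\to1$ and *$y$-edges* $0\to-1$, $-1\to-2$, $-2\to-1$. The set $E$ indexes the following variables:

- $P_v^\sigma$, for each vertex $v$ and unknown $F_\sigma$;
- a key $L_v^\kappa$, for each vertex $v$ and equation $\kappa$ of the forms (6);
- a key $C_{vw}$, for each edge $v\to w$.

Let $\Xi_v$ be the collection of all $P_v^\sigma$ and $L_v^\kappa$ at $v$. For an equation $\kappa$, let $\alpha$ be the index on its left side and $J$ the set of indices on its right side, and put $P_v^J=(P_v^\beta,\ \beta\in J)$. We drop the superscript $\kappa$ when it is clear.

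Two variables are *equivalent given $W$* if each has zero entropy given the other and $W$. We impose the following conditions.

**(i)** The variables $P_0^0,\dots,P_0^s$ are independent. For each equation, $I(L_0;P_0^\alpha)=I(L_0;P_0^J)=0$.

**(ii)** For each edge $v\to w$, and all $\sigma$ and $\kappa$,
$$I(C_{vw};\Xi_v)=H(P_w^\sigma|P_v^\sigma,C_{vw})=H(L_w^\kappa|L_v^\kappa,C_{vw})=0.$$

**(iii)** For a sum equation, $P_v^\alpha$ and $P_v^J$ are equivalent given $L_v$ at every vertex. For $F_\alpha=xF_\beta$ this is required only at $v\le0$; in addition, on each $x$-edge $v\to w$, the variables $P_w^\alpha$ and $P_v^J$ are equivalent given $(L_v,C_{vw})$. The requirement for $F_\alpha=yF_\beta$ is symmetric.

These are linear equations among joint entropies. Let $\mathcal A$ consist of the singletons and all sets whose entropies occur in them. Put $E_r=\{P_1^r,C_{01}\}$.

Let $m_v^\sigma$ be the first, second or third entry of $m^\sigma$, according as $v=0$, $v>0$ or $v<0$. Let $m_v^J$ and $m_v$ be the sums of $m_v^\sigma$ over $\sigma\in J$ and over all $\sigma$. Put $c_r=m_1+m_0^r$. The values $\eta$ are determined by the next construction.

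*Proof of part 2.* Take a solution with coefficients $\mu_\sigma(i,j)$ and the given moments. For a large integer $k$, give each $\sigma$ a collection of $\lfloor k\mu_\sigma(i,j)\rfloor$ tokens with label $(i,j)$, for every $(i,j)$. There are finitely many tokens in all.

A token $t$ of $\sigma$ with label $(i,j)$ contributes these coordinates to $P_v^\sigma$:

- $(t,0)$ if $v=0$;
- $(t,1),\dots,(t,i)$ if $v>0$;
- $(t,1),\dots,(t,j)$ if $v<0$.

Fill all coordinates at all five vertices with independent uniform bits. By dominated convergence, the length of $P_v^\sigma$ is $km_v^\sigma+o(k)$.

For an edge $v\to w$, let $\tau_{vw}$ be the linear map over $\mathbb F_2$ that moves the bit at $(t,l)$ to $(t,l+1)$. It discards the bit if that coordinate does not exist, and fills the other coordinates with zeros.

For each equation, match the tokens of $J$ injectively with tokens of $\alpha$. For a sum the matching preserves labels. For multiplication by $x$ or $y$ it is a bijection that raises the corresponding label by one. Let $\pi_v$ restrict $P_v^\alpha$ to the coordinates that also exist in $P_v^J$ under this matching. Then $\pi_v$ is onto, and $\pi_w\tau_{vw}=\tau_{vw}\pi_v$. Define
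$$C_{vw}=\big(P_w^\sigma+\tau_{vw}P_v^\sigma\big)_\sigma,\qquad L_v=P_v^J+\pi_vP_v^\alpha .$$

Conditions (i) and (ii) hold exactly. The last identity in (ii) follows from
$$L_w=\tau_{vw}L_v+C_{vw}^J+\pi_wC_{vw}^\alpha .$$
The vertex conditions in (iii) hold up to $\dim\ker\pi_v$. This is $o(k)$, since $m_v^\alpha=m_v^J$ at those vertices. The edge conditions in (iii) hold exactly, because there $\tau_{vw}P_v^\alpha$ and $\pi_vP_v^\alpha$ consist of the same bits.

Divide the entropy vector by $k$ and take a limit point $g\in\overline\Gamma_E^*$. It satisfies (i)–(iii), and
$$\begin{gathered}
g(P_v^\sigma)=m_v^\sigma,\qquad g(\Xi_v)=m_v,\qquad g(L_v)=g(P_v^J)=m_v^J,\\
g(L_v,P_v^\alpha)=m_v^\alpha+m_v^J,\qquad g(L_v,P_v^J)=2m_v^J .
\end{gathered}$$
Adjoining $C_{vw}$ to any subcollection of $\Xi_v$ adds $m_w$. Every other value of $g$ on $\mathcal A$ is determined from these by (i)–(iii). So the restriction of $g$ to $\mathcal A$ is rational and depends only on the moments, and we define $\eta$ to be this restriction.

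Finally, $\tau_{01}$ retains exactly the tokens with $i\ge1$. Hence
$$g(E_r)=m_1+m_0^r-F_r(0,1)=c_r-F_r(0,1).$$

*Proof of part 1.* Let $g\in\mathcal G$, so that $g$ satisfies (i)–(iii). Take distributions whose entropy vectors tend to $g$.

From each distribution build a process indexed by $l\in\mathbb Z$. Position $0$ has vertex $0$. Positions $1,2,3,4,\dots$ have vertices $1,2,1,2,\dots$, and the negative positions have the negatives of these. Draw $\Xi(0)$ with the law of $\Xi_0$. For each outward step from $l$ to $l'$, with vertices $v\to w$, draw $(C(l'),\Xi(l'))$ from the conditional law of $(C_{vw},\Xi_w)$ given $\Xi_v=\Xi(l)$, conditionally independently of everything drawn before. Each triple $(\Xi(l),C(l'),\Xi(l'))$ then has the law of $(\Xi_v,C_{vw},\Xi_w)$.

Pass to a subsequence on which the entropy of every finite collection converges. The limits obey the Shannon inequalities and the Markov property, and satisfy (i)–(iii) exactly at the corresponding positions. We compute with these limits.

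Fix a window $|l|\le k$, and let $\boldsymbol C$ be all the keys $C(l)$ in it. By the Markov property and (ii), each key is independent of everything drawn before it. Hence
$$I(\boldsymbol C;\Xi(0))=0.\tag{11}$$
By (ii) and induction, $P^\sigma(l)$ is determined by $(P^\sigma(0),\boldsymbol C)$, and $L^\kappa(l)$ is determined by $(L^\kappa(0),\boldsymbol C)$. For $0\le i,j<k$ define
$$\mu_\sigma(i,j)=I\big(P^\sigma(i);P^\sigma(-j)\,\big|\,P^\sigma(i+1),P^\sigma(-j-1),\boldsymbol C\big)\in[0,m_0^\sigma].\tag{12}$$

Fix an equation, and define $\mu_J$ by (12) with $P^J$ in place of $P^\sigma$. By (i) and (11), the processes $P^\sigma$ are independent given $\boldsymbol C$, so $\mu_J=\sum_{\beta\in J}\mu_\beta$. For the same reason, given $\boldsymbol C$, the key $L(0)$ is independent of the process $P^\alpha$, and it is also independent of the process $P^J$. We may therefore add $L(0)$ to the conditioning without changing $\mu_\alpha$ or $\mu_J$.

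Given $(L(0),\boldsymbol C)$, all the keys $L(l)$ of this equation are known, and (iii) applies.

- For a sum, $P^\alpha(l)$ is equivalent to $P^J(l)$ for all $l$. Thus $\mu_\alpha=\sum_{\beta\in J}\mu_\beta$.
- For $F_\alpha=xF_\beta$, the variable $P^\alpha(l)$ is equivalent to $P^\beta(l)$ for $l\le0$, and $P^\alpha(l+1)$ is equivalent to $P^\beta(l)$ for $l\ge0$. Thus $\mu_\alpha(i+1,j)=\mu_\beta(i,j)$ within the window. Also $\mu_\alpha(0,j)=0$, since $P^\alpha(0)$ and $P^\alpha(1)$ are equivalent.
- The case $F_\alpha=yF_\beta$ is symmetric.

Since $m^0=(1,0,0)$, the array $\mu_0$ equals 1 at $(0,0)$ and vanishes elsewhere. Moreover,
$$\mu_r(0,0)\le H\big(P^r(0)\,\big|\,P^r(1),C(1)\big)=m_0^r+m_1-g(E_r)=c_r-g(E_r).$$
Let $k\to\infty$ along a subsequence on which every coefficient converges. The limiting arrays solve the elementary system and satisfy the required bound. ∎
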